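\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\proofname}{\bf Proof}
\newcommand{\HH}{\mathbb{H}\mathrm{H}}
\newcommand{\OH}{\mathbb{O}\mathrm{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\begin{center}
{\LARGE\bf K\"ahler identities for ground states\\[3mm]
and Corlette's gap for critical exponents}
\end{center}
\begin{center}
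Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $\Gamma$ be a discrete group of infinite covolume acting on the
quaternionic hyperbolic space $\HH^n$, $n\geq 2$, or on the Cayley plane
$\OH^2$. Corlette proved that its critical exponent is at most $4n$,
respectively $16$. We show that none of these bounds is optimal. For $\OH^2$
the exponent is at most $11+\sqrt{21}$. For $\HH^n$ it is at most $4n-1$
when $n\geq 9$, and at most $4n-\frac43+O(\frac1n)$ for large $n$. The proof
applies the K\"ahler identities of a parallel differential form to the
logarithm of a positive eigenfunction. For $n\geq 3$ the underlying spectral
estimate holds on every complete quaternionic-K\"ahler manifold of negative
scalar curvature and infinite volume.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

\subsection{Holonomy groups of hyperbolic spaces}

A differential form is {\bf parallel} when its covariant derivative
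vanishes. Three of the four families of negatively curved symmetric spaces
carry such a form in an intermediate degree. Scale the metric so that the
largest sectional curvature is $-1$, and let $Q$ be the exponential growth
rate of the volume of balls. The spaces are as follows.

\medskip
\begin{center}
\begin{tabular}{|l|l|l|l|}
\hline
Space & Holonomy & Parallel form & $Q$\\ \hline
$\mathbb{R}\mathrm{H}^n$ & $SO(n)$ & none & $n-1$\\ \hline
$\mathbb{C}\mathrm{H}^n$ & $U(n)$ & degree 2 & $2n$\\ \hline
$\HH^n$, $n\geq2$ & $Sp(n)Sp(1)$ & degree 4 & $4n+2$\\ \hline
$\OH^2$ & $Spin(9)$ & degree 8 & $22$\\ \hline
\end{tabular}
\end{center}
\medskip

The forms in the last two rows are a source of rigidity. Corlette used
them to prove superrigidity of lattices \cite{Co2}. We use them to study
the discrete groups which are not lattices.

\subsection{Critical exponents and Corlette's gap}

Let $X$ be one of these spaces and $\Gamma$ a discrete group of its
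isometries. The {\bf critical exponent} $\delta(\Gamma)$ is the infimum of
all $s\geq0$ for which $\sum_{\gamma\in\Gamma}e^{-s\,d(o,\gamma o)}$ converges. It
equals $Q$ for a lattice. For a non-elementary geometrically finite group
it is the Hausdorff dimension of the limit set in the natural
boundary metric \cite{Co1,CI}. It is related to the bottom $\lambda_0$ of
the $L^2$-spectrum of the Laplacian by the
Elstrodt--Patterson--Sullivan formula (\cite{Su}; \cite[\S4]{Co1} for all $X$):
\begin{equation}\label{EPS}
\lambda_0(\Gamma\backslash X)=\delta(Q-\delta)\qquad\text{if }\ \delta=\delta(\Gamma)\geq Q/2 .
\end{equation}
The proof sums a Green function over an orbit, and allows $\Gamma$ to have
torsion.

In real hyperbolic space, groups of infinite covolume can have exponents
arbitrarily close to $Q$. Dey and Liu showed the same for
$\mathbb{C}\mathrm{H}^2$ and $\mathbb{C}\mathrm{H}^3$ \cite{DL}.
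In the last two rows of the table there is a gap. In 1990 Corlette proved
that a group of infinite covolume satisfies
\begin{equation}\label{Cor}
\delta(\Gamma)\leq 4n\ \text{ on }\HH^n,\qquad \delta(\Gamma)\leq16\ \text{ on }\OH^2
\end{equation}
(\cite{Co1}). Equivalently, $\lambda_0\geq 8n$, respectively
$\lambda_0\geq96$. Higher rank analogues are due to Leuzinger \cite{Le}
and Quint \cite{Qu}. Connell, Farb and McReynolds used \eqref{Cor} to bound
the homological dimension of $\Gamma$ \cite{CFM}.

Corlette's numbers come from Kostant's list of spherical unitary
representations \cite{Ko}, where they mark the end of the complementary
series. Therefore no argument valid for all unitary representations can
improve them. The obvious examples give less. Lattices of $\HH^{n-1}$
have exponent $4n-2$, and lattices of an octonionic line in $\OH^2$ have
exponent $14$. This leaves the question whether \eqref{Cor} is sharp.
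To our knowledge it has remained open, and \eqref{Cor} has not been improved
in any dimension.

\subsection{The gap is wider than Corlette's}

We answer this question negatively in all cases. Put
\[
\Lambda_n=(n+2)^2\ \text{ for } n=3,4,5,\qquad
\Lambda_n=\frac{40(n-2)(n-3)(3n-2)}{(3n-7)^2}\ \text{ for } n\geq6 .
\]

\begin{theorem}\label{main}
Let $\Gamma$ be a discrete group of isometries of $X$, of infinite covolume.
\begin{description}
\item[(i)] If $X=\OH^2$, then $\delta(\Gamma)\leq 11+\sqrt{21}<15.6$.
\item[(ii)] If $X=\HH^n$ with $n\geq3$, then
\[\delta(\Gamma)\leq 2n+1+\sqrt{(2n+1)^2-\Lambda_n}<4n .\]
This bound is at most $4n-1$ for $n\geq9$, and equals
$4n-\frac43+O(\frac1n)$.
\item[(iii)] If $X=\HH^2$, then $\delta(\Gamma)\leq 8-\varepsilon$, where
$\varepsilon>0$ does not depend on $\Gamma$.
\end{description}
\end{theorem}

\begin{proof}
See Subsection \ref{comp} for (i) and (ii), and Subsection \ref{plane} for (iii).
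\end{proof}

We do not determine the best constants, and our $\varepsilon$ is not
explicit. Part (ii) depends only on the holonomy, in the following sense.

\begin{theorem}\label{mainQK}
Let $M$ be a complete connected quaternionic-K\"ahler manifold of dimension
$4n\geq12$, with $\Ric=-4(n+2)g$ and infinite volume. Then
$\lambda_0(M)\geq\Lambda_n$.
\end{theorem}

\begin{proof}
This is part of Theorem \ref{spec}.
\end{proof}

The same manifolds were studied by Kong, Li and Zhou \cite{KLZ}, who
proved the opposite estimate $\lambda_0\leq(2n+1)^2$.

\subsection{The twisted differential and positivity}

Verbitsky \cite{V} attached to any parallel form a derivation $d_c$ of the
de Rham algebra, and proved that it satisfies the K\"ahler identities.
He used it to study formality. We apply it to functions. The relation
$d^*dd_c=d_cd^*d$ then becomes a conservation law for the Hessian.
Its integrated form is a variant of Corlette's Bochner formula \cite{Co2},
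and gives exactly \eqref{Cor}.

The extra information available on $\Gamma\backslash X$ is that the
eigenfunction $u$ belonging to $\lambda_0$ is positive. We can therefore
form $d_c\log u=u^{-1}d_cu$. A tensor quadratic in this form gives a second
identity, which has no counterpart for a general unitary representation.

Here is the motivation. If $\lambda_0=8n$, equality in the Bochner formula
should make $u$ an eigenfunction on each quaternionic line. Harnack's
inequality on these lines then gives $|\nabla\log u|^2\leq16$, while the
average of $|\nabla\log u|^2$ is $8n$. Our second identity is a quantitative
substitute for this argument. Passing to $\log u$ follows Cheng and Yau
\cite{CY}. Combining several divergence identities is in the spirit of
Gidas and Spruck \cite{GS}.

\section{Functions on a manifold with a parallel form}

We identify vectors with covectors, and symmetric 2-tensors with symmetric
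endomorphisms. On functions, $\Delta=d^*d=-\tr\nabla^2$. The letter $C$ in
an estimate denotes a constant. Everything applies also to orbifolds
$\Gamma\backslash X$: one works with invariant objects on $X$ and
integrates over a fundamental domain.

\subsection{The twisted differential and the Hessian}

Let $\omega$ be a parallel form of even degree $k$, and $L_\omega$ the
exterior multiplication by $\omega$. The {\bf twisted differential} is
$d_c=[L_\omega,d^*]$. On functions, $d_cv=\iota_{\nabla v}\omega$.

\begin{theorem}[{\cite[Section 2]{V}}]\label{KI}
The operator $d_c$ is an odd derivation of the de Rham algebra, and it
anticommutes with $d$ and with $d^*$.
\end{theorem}

Let $J$ be the linear operator on symmetric 2-tensors defined by
\[J(z\otimes z)(x,y)=\la\iota_x\iota_z\omega,\iota_y\iota_z\omega\ra .\]

\begin{proposition}\label{conserv}
Suppose that $|\iota_z\omega|^2=\mu|z|^2$ for all vectors $z$, with $\mu$
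constant. Then every smooth function $v$ satisfies
\[\dv J(\nabla^2v)=-\mu\Ric(\nabla v,\cdot).\]
\end{proposition}

\begin{proof}
Put $A=\nabla^2v$ and $E(x,y)=\la\iota_x\,dd_cv,\iota_y\omega\ra$. In an
orthonormal frame, $dd_cv=\sum A_{ij}\,e_i\wedge\iota_{e_j}\omega$. We have
\[\la\iota_x(z\wedge\iota_z\omega),\iota_y\omega\ra
=\mu\la x,z\ra\la y,z\ra+\la\iota_x\iota_z\omega,\iota_y\iota_z\omega\ra,\]
so $E=\mu A+J(A)$ by linearity. Theorem \ref{KI} gives
$d^*dd_cv=d_c\Delta v$. Since $\omega$ is parallel,
\[(\dv E)(y)=-\la d^*dd_cv,\iota_y\omega\ra
=-\la \iota_{\nabla\Delta v}\,\omega,\iota_y\omega\ra=\mu\,(d\tr A)(y).\]
It remains to subtract $\mu$ times the Ricci identity
$\dv A=d\tr A+\Ric(\nabla v,\cdot)$.
\end{proof}

\subsection{Ground states and the mean}

Let $M$ be complete, connected and non-compact, with $\Ric=-\rho g$, and put
$\lambda=\lambda_0(M)$. There is a smooth function $u>0$ with
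$\Delta u=\lambda u$ \cite{Su}. We call it a {\bf ground state}. It need not
be square integrable. Write
\[v=\log u,\qquad m=\nabla v,\qquad t=|m|^2,\qquad A=\nabla^2v .\]
By the Cheng--Yau gradient estimate \cite{CY}, $t$ is bounded in terms of
$\dim M$, $\rho$ and $\lambda$. We have
\begin{equation}\label{trA}
\tr A=-\lambda-t,\qquad\nabla t=2Am .
\end{equation}
The {\bf weighted divergence} of a vector field $V$ is
\[\D V=u^{-2}\dv(u^2V)=\dv V+2\la m,V\ra .\]
From \eqref{trA} and the Ricci identity we get
\begin{equation}\label{basic}
\D m=t-\lambda,\qquad \D(tm)=t(t-\lambda)+2A(m,m),\qquad
\D(Am)=|A|^2-\rho t .
\end{equation}

\begin{lemma}\label{mean}
On the space of measurable functions bounded by a multiple of $1+|A|^2$
there is a positive linear functional $\E$, with $\E1=1$, such that
\[\E(\D V)=0\]
whenever $V$ is locally Lipschitz, $|V|\leq C(1+|A|)$ and
$|\D V|\leq C(1+|A|^2)$. It vanishes on functions which are zero almost
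everywhere.
\end{lemma}

\begin{proof}
For $\eta\in C_c^\infty(M)$, integration by parts gives
\[\int\big(|d(u\eta)|^2-\lambda u^2\eta^2\big)=\int u^2|d\eta|^2 .\]
As $\lambda$ is the bottom of the spectrum, there are $\eta_j\in C_c^\infty(M)$ with
$\int u^2\eta_j^2=1$ and $\int u^2|d\eta_j|^2\to0$. For a locally Lipschitz
field $V$,
\begin{equation}\label{parts}
\Big|\int(\D V)u^2\eta_j^2\Big|\leq
2\Big(\int|V|^2u^2\eta_j^2\Big)^{1/2}\Big(\int u^2|d\eta_j|^2\Big)^{1/2}.
\end{equation}
Take $V=Am$. By \eqref{basic}, the numbers $I_j=\int|A|^2u^2\eta_j^2$ satisfy
$I_j\leq C+C\sqrt{I_j}$, so they are bounded. Define $\E F$ as the limit of
$\int Fu^2\eta_j^2$ along a non-principal ultrafilter. Now \eqref{parts}
gives $\E(\D V)=0$.
\end{proof}

We call $\E$ {\bf the mean}. By \eqref{basic},
\begin{equation}\label{moments}
\E t=\lambda,\qquad \E\big(t^2+2A(m,m)\big)=\lambda^2 .
\end{equation}

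\section{Holonomy $Sp(n)Sp(1)$ and $Spin(9)$}

\subsection{Linear algebra of lines}

\begin{definition}
A manifold $M$ is {\bf of type $(4,n)$}, $n\geq2$, if it is
quaternionic-K\"ahler of dimension $4n$ with $\Ric=-4(n+2)g$. It is
{\bf of type $(8,2)$} if it is locally isometric to $\OH^2$. For $M$ of type
$(k,n)$, we write $X$ for the model space $\HH^n$ or $\OH^2$, and put
\[N=kn,\qquad l=k-1,\qquad \rho=N+3k-4,\qquad
\beta=(k-2)(N-k),\qquad\lambda_*=(k-2)N .\]
\end{definition}

Thus $\dim M=N$ and $\Ric=-\rho g$, and $\lambda_*$ is Corlette's number
$8n$ or $96$. We use the following standard facts (\cite[Chapter 14]{Be},
\cite{BG}, \cite{KLZ}).

The group $K=Sp(n)Sp(1)$ or $Spin(9)$ fixes a non-zero $k$-form, which
defines a parallel form $\omega$ on $M$. It acts transitively on the unit
sphere of a tangent space. Every vector $z\neq0$ lies in a unique
quaternionic or octonionic {\bf line}, of real dimension $k$. Denote by
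$\Pi_z$ the orthogonal projection to this line, and by $P_z$ the projection
to the complement of $z$ in it. The stabilizer of $z$ in $K$ acts on the
images of $P_z$ and $1-\Pi_z$ by inequivalent irreducible representations.
On the model space,
\begin{equation}\label{curv}
R(\cdot,z)z=-(|z|^2g-z\otimes z)-3|z|^2P_z .
\end{equation}
The Busemann function of $X$ with unit gradient $e$ has Hessian
\[B_0(e)=g-e\otimes e+P_e .\]
Finally, on every $M$ of type $(k,n)$,
\begin{equation}\label{sect}
\la P_e,R(\cdot,e)e\ra=-4l\qquad\text{for all unit vectors }e .
\end{equation}

By \eqref{curv}, $|z|^2P_z$ is quadratic in $z$. Hence there is a parallel
linear operator $B\mapsto\widehat B$ on the symmetric 2-tensors of $M$ with
$\widehat{z\otimes z}=|z|^2P_z$. It is self-adjoint, because the sectional
curvature of $X$ is symmetric in its two arguments.

\begin{claim}\label{alg}
Let $A$ be a symmetric tensor, $H=A+\widehat A$, and $e$ a unit vector. Put
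$h=H(e,e)$ and $w=He-he$. Then $h=\la A,\Pi_e\ra$, the vector $w$ is
orthogonal to the line of $e$, $\tr H=k\tr A$, and
\begin{equation}\label{HA}
\la H,A\ra=\frac{|H|^2}{k}\geq h^2+2|w|^2+\frac{(\tr A-h)^2}{n-1}.
\end{equation}
\end{claim}

\begin{proof}
Let $\Phi(B)=B+\widehat B$. For a unit vector $z$ we have
$\Phi(z\otimes z)=\Pi_z$, and hence $\Phi(\Pi_z)=k\Pi_z$. So $\Phi^2=k\Phi$,
and $\Phi$ multiplies traces by $k$. As $\Phi$ is self-adjoint, we obtain the
equality in \eqref{HA}, and also
\begin{equation}\label{Hzz}
H(z,z)=\la A,\Pi_z\ra,\qquad \la H,\Pi_z\ra=kH(z,z).
\end{equation}

Write $H$ in blocks with respect to the line of $e$ and its complement.
By \eqref{Hzz}, the first diagonal block is $h$ times the identity. In
particular, $w$ is orthogonal to the line. The second diagonal block has
trace $k(\tr A-h)$, so its squared norm is at least $k(\tr A-h)^2/(n-1)$.

For the off-diagonal part, take a unit vector $y$ orthogonal to the line.
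Put $e_s=e\cos s+y\sin s$, and let $\dot\Pi$ be the derivative of
$\Pi_{e_s}$ at $s=0$. This tensor is off-diagonal. Applying \eqref{Hzz} to
$\Pi_e=\Phi(e\otimes e)$ gives $\la\Pi_e,\Pi_{e_s}\ra=k\cos^2s$, so
$|\dot\Pi|^2=2k$. Applying it to $H$ gives $\la H,\dot\Pi\ra=2k\la w,y\ra$.
By Cauchy--Schwarz, the off-diagonal part of $H$ has squared norm at least
$2k|w|^2$. The three estimates add up to \eqref{HA}.
\end{proof}

\subsection{The K\"ahler identity and Corlette's bound}

\begin{proposition}\label{divH}
Let $v$ be a smooth function on a manifold of type $(k,n)$, and put
$A=\nabla^2v$, $H=A+\widehat A$. Then
\[\dv H=d\tr A+\beta\,dv .\]
\end{proposition}

\begin{proof}
Proposition \ref{conserv} applies with $\mu>0$, because $K$ is transitive on
the sphere. By Schur's lemma for the stabilizer of $z$, there are constants
$q,r$ such that
\begin{equation}\label{J}
J(z\otimes z)=q\,(|z|^2g-z\otimes z)+r\,\widehat{z\otimes z}.
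\end{equation}
Thus $J(A)=q((\tr A)g-A)+r\widehat A$. Proposition \ref{conserv} and the
Ricci identity give
\[r\dv\widehat A=(\mu-q)\rho\,dv .\]
If $r=0$, this forces $q=\mu$. But the trace of \eqref{J} reads
$(k-1)\mu=(N-1)q+lr$, and $k<N$. Hence $r\neq0$. It follows that
$\dv H=d\tr A+\beta'dv$, with $\beta'$ depending only on $k$ and $n$.

To find $\beta'$, take a Busemann function on $X$, with gradient $e$.
Then $A=g+\Pi_e-2e\otimes e$ has constant trace $2l+N-k$, and
$H=kg+(k-2)\Pi_e$. So $He=2le$, and
\[\beta'=\dv(He)-\la H,A\ra=2l(2l+N-k)-4l^2-k(N-k)=\beta .\qedhere\]
\end{proof}

We recover Corlette's bound as follows.

\begin{corollary}\label{gap}
If $M$ is complete, connected, of type $(k,n)$ and of infinite volume, then
$\lambda_0(M)\geq\lambda_*$.
\end{corollary}

\begin{proof}
Let $v\in C_c^\infty(M)$. Since $|H|^2\geq(\tr H)^2/N$,
Claim \ref{alg} and Proposition \ref{divH} give
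\[\frac1n\|\Delta v\|^2\leq\int\la H,A\ra=\|\Delta v\|^2-\beta\|dv\|^2 .\]
This says that $\|\Delta v\|^2\geq\lambda_*\la\Delta v,v\ra$. As $\Delta$ is
essentially self-adjoint, its spectrum lies in
$\{0\}\cup[\lambda_*,\infty)$. An isolated point $0$ of the spectrum would
be an eigenvalue. Its eigenfunction would be constant, which is impossible
in infinite volume.
\end{proof}

\section{Ground states on manifolds of type $(k,n)$}

\subsection{Three relations for the mean}

Let $M$ be as in Corollary \ref{gap}, so that $\lambda=\lambda_0(M)>0$.
Fix a ground state, and put $H=A+\widehat A$. The set $\{m=0\}$ has measure
zero. Indeed, $A=\nabla m$ vanishes almost everywhere on it, whereas
$\tr A=-\lambda$ there. Outside this set, let $e=m/|m|$, define $h$ and $w$
as in Claim \ref{alg}, and put
\[a=A(e,e),\qquad c=\frac1l\la P_e,A\ra,\qquad x=a+t-\lambda .\]
Thus $h=a+lc$. Finally, let $L=\frac{n+1}{n}\lambda$.

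\begin{proposition}\label{three}
In this notation,
\begin{align}
&\E(x^2+2\lambda x)=\E a^2,\label{R1}\\
&\E\Big((x+lc+L)^2+\frac{2(n-1)}{n}|w|^2\Big)\leq
\frac{(n-1)^2}{n^2}\,\lambda(\lambda-\lambda_*),\label{R2}\\
&\E\Big(lc(c-x)-\frac34|w|^2\Big)\leq4l\lambda .\label{R3}
\end{align}
\end{proposition}

\begin{proof}
We have $x^2+2\lambda x=a^2+(t^2+2ta)-\lambda^2$. So \eqref{R1} follows
from \eqref{moments}.

For \eqref{R2}, use Proposition \ref{divH} and \eqref{trA}:
\[\D(Hm)=\la H,A\ra-2ta+\beta t+2th .\]
Put $y=h+t$, so that $\tr A-h=-(\lambda+y)$. By \eqref{HA},
\[\D(Hm)\geq y^2+\frac{(\lambda+y)^2}{n-1}+2|w|^2-(t^2+2ta)+\beta t .\]
The first two terms on the right add up to
$\frac{n}{n-1}(y+\frac\lambda n)^2+\frac{\lambda^2}{n}$, and
$y+\frac\lambda n=x+lc+L$. Take the mean, using \eqref{moments} and
$\beta=\frac{n-1}{n}\lambda_*$. This gives \eqref{R2}.

To prove \eqref{R3}, consider
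\[\Sigma=\widehat{m\otimes m}=tP_e,\qquad V=\Sigma Am-\la\Sigma,A\ra\,m .\]
By \eqref{J}, $r\Sigma$ is the second summand of the tensor
$\la\iota_\cdot\,d_cv,\iota_\cdot\,d_cv\ra$. Differentiating the identity
$\widehat{z\otimes z}\,z=0$ in the direction $m$ gives
\[(z\otimes m+m\otimes z)^{\wedge}\,z=-\widehat{z\otimes z}\,m .\]
Writing $A$ as a combination of tensors $z\otimes z$, we obtain
$\dv\Sigma=-\widehat Am$. Also, for every vector $\xi$,
\[\nabla_\xi(Am)=(\nabla_mA)\xi+A^2\xi+R(\xi,m)m .\]
Together with \eqref{sect}, these formulas give
\[\dv(\Sigma Am)=-\la\widehat Am,Am\ra+\la\Sigma,\nabla_mA\ra
+\la\Sigma,A^2\ra-4lt^2 .\]
On the other hand, $\la\Sigma,A\ra=\widehat A(m,m)=lct$, and
\[\dv\big(\la\Sigma,A\ra m\big)=\la\Sigma,\nabla_mA\ra
+2\la\widehat Am,Am\ra-lct(\lambda+t).\]
The third derivatives of $v$ cancel in the difference. Since
$\la m,V\ra=-lct^2$, we find
\begin{equation}\label{DV}
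\D V=\la\Sigma,A^2\ra-3\la\widehat Am,Am\ra-4lt^2-lct(t-\lambda).
\end{equation}

Now write $Ae=ae+p+p'$, with $p=P_eAe$ and $p'$ orthogonal to the line of $e$.
Then $\la\nabla t,V\ra=2t^2(|p|^2-lac)$. So \eqref{DV} gives
\[\D(V/t)=\la P_e,A^2\ra-3\la\widehat Ae,Ae\ra-4lt-lc(t-\lambda)-2|p|^2+2lac .\]
Looking at the entries of $A$ within the line of $e$, we see that
$\la P_e,A^2\ra\geq|p|^2+lc^2$. Also, $\widehat Ae=he+w-Ae$, and hence
\[\la\widehat Ae,Ae\ra=lac-|p|^2-|p'|^2+\la w,p'\ra\leq lac-|p|^2+\frac14|w|^2 .\]
Therefore
\begin{equation}\label{DVt}
\D(V/t)\geq lc(c-x)-4lt-\frac34|w|^2 .
\end{equation}
As a function of $(m,A)$, the field $V/t$ is linear in $A$, homogeneous of
degree one in $m$, and smooth for $m\neq0$. Extended by zero, it is
therefore locally Lipschitz on $M$. It satisfies the bounds of
Lemma \ref{mean}, because $t$ is bounded. The mean of \eqref{DVt} is
\eqref{R3}.
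\end{proof}

\begin{remark}
The constants can be checked on $M=X$ with $u=e^{-Qb/2}$, where $b$ is a
Busemann function. There $t=\lambda=Q^2/4$, $a=x=0$, $w=0$ and $c=-Q$.
Both \eqref{R2} and \eqref{R3} become equalities.
\end{remark}

\subsection{Computation of the bound}\label{comp}

\begin{theorem}\label{spec}
Let $M$ be complete, connected, of type $(k,n)$ and of infinite volume.
\begin{description}
\item[(i)] If $k=8$, then $\lambda_0(M)\geq100$.
\item[(ii)] If $k=4$ and $n\geq3$, then $\lambda_0(M)\geq\Lambda_n$.
\end{description}
\end{theorem}

\begin{proof}
Put $\theta=\frac{(k+1)(n+1)}{2n}$, and choose a number $\psi>0$ with
$k-\frac{l\psi}{4}\geq\theta$. Explicitly, this condition is
\begin{equation}\label{adm}
\psi\leq\frac{2(3n-5)}{3n}\ \text{ for }k=4,\qquad
\psi\leq\frac57\ \text{ for }k=8 .
\end{equation}
In both cases $\frac34\psi\leq\frac{2(n-1)}{n}$. So we can add $\psi$ times
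\eqref{R3} to \eqref{R2} and drop the terms with $w$:
\begin{equation}\label{upper}
\E\big((x+lc+L)^2+l\psi c(c-x)\big)\leq
\frac{(n-1)^2}{n^2}\lambda(\lambda-\lambda_*)+4l\psi\lambda .
\end{equation}
Completing the square in $c$, we write the function under the mean as
\[l(l+\psi)\Big(c+\frac{L+(1-\psi/2)x}{l+\psi}\Big)^2
+\frac{\psi}{l+\psi}\Big(L^2+(k+1)Lx+\big(k-\tfrac{l\psi}{4}\big)x^2\Big).\]
Since $(k+1)L=2\theta\lambda$, the last bracket is at least
$L^2+\theta(x^2+2\lambda x)$. By \eqref{R1}, its mean is at least $L^2$.
Substituting in \eqref{upper} and multiplying by $n^2/\lambda$, we obtain
\begin{equation}\label{final}
\Big((n-1)^2-\frac{\psi(n+1)^2}{l+\psi}\Big)\lambda\ \geq\
(n-1)^2\lambda_*-4ln^2\psi .
\end{equation}
It remains to choose $\psi$ satisfying \eqref{adm}.

For $k=8$, take $\psi=\frac12$. Then \eqref{final} reads
$\frac25\lambda\geq40$.

For $k=4$ and $n=3,4,5$, take $\psi=\frac{(n-1)(n-2)}{2n}$. Then
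\eqref{final} reads
\[\frac{2n(n-1)}{n+2}\,\lambda\geq2n(n-1)(n+2).\]

For $k=4$ and $n\geq6$, take $\psi=\frac{2(3n-5)}{3n}$. Then \eqref{final}
reads
\[\frac{n(3n-7)^2}{5(3n-2)}\,\lambda\geq8n(n-2)(n-3).\]
These are the required bounds.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main} (i) and (ii)]
By \eqref{EPS}, we always have
\[\delta(\Gamma)\leq Q/2+\sqrt{Q^2/4-\lambda_0(\Gamma\backslash X)} .\]
Theorem \ref{spec} now gives the two main inequalities. The values
$\delta=4n$ and $\delta=4n-1$ correspond to $\lambda_0=8n$ and
$\lambda_0=12n-3$. For $n=3,4,5$ we have $\Lambda_n-8n=(n-2)^2>0$. For
$n\geq6$,
\[\Lambda_n-8n=\frac{8(n-4)(2n-3)(3n-5)}{(3n-7)^2}>0,\]
\[\Lambda_n-(12n-3)=\frac{(n-9)(12n^2-41n+37)}{(3n-7)^2},\]
and the last expression is non-negative for $n\geq9$. The asymptotic
statement follows from $\Lambda_n=\frac{40}{3}n+O(1)$.
\end{proof}

\subsection{The quaternionic hyperbolic plane}\label{plane}

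For type $(4,2)$, the relations of Proposition \ref{three} are consistent
with $\lambda=\lambda_*=16$, but only in a rigid way. We exclude this case
with the following lemma.

\begin{lemma}\label{nob}
There is no smooth function $b$ on $\HH^2$ whose gradient $e$ and Hessian
$B$ satisfy
\[|e|=1,\qquad\tr B=8,\qquad\la P_e,B\ra=6 .\]
\end{lemma}

\begin{proof}
The gradient lines of $b$ are complete geodesics. Along such a line
$\gamma$, the 1-Lipschitz function $b$ is touched from above at $\gamma(0)$ by
$b(\gamma(-s))+d(\cdot,\gamma(-s))$, for every $s>0$. Letting $s\to\infty$
gives $B\leq B_0(e)$. The same argument for $-b$ gives $B\geq-B_0(e)$.

The tensor $B_0(e)-B$ is non-negative and has zero trace on the line of
$e$. So it annihilates this line. On the 4-dimensional complement, $B$ has
trace $2$ and eigenvalues in $[-1,1]$. Bochner's formula gives
$|B|^2=-\Ric(e,e)=16$, so the squares of these four eigenvalues add up to $4$.
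Hence they are $1,1,1,-1$. Locally, then,
\[B=B_0(e)-2f\otimes f,\]
where $f$ is a smooth unit vector field orthogonal to the line of $e$.

Let $I_1,I_2,I_3$ be a local basis of the quaternionic structure. The
derivative of $B_0$ at $e$ in the direction $f$ is
\[T=-e\otimes f-f\otimes e+T',\qquad
T'=\sum_i(I_ie\otimes I_if+I_if\otimes I_ie).\]
The Hessian $B$ satisfies the Codazzi equation
$(\nabla_\xi B)\zeta-(\nabla_\zeta B)\xi=R(\xi,\zeta)e$. At a given point,
subtract the same equation for the Busemann function whose gradient there is
$e$. For $\xi=f$ and $\zeta\perp f$, the difference is
\[T\zeta+\la\nabla_ff,\zeta\ra f-\nabla_\zeta f=0 .\]
Separating the component along $f$, we get $\nabla_ff=e$ and
$\nabla_\zeta f=T'\zeta$. In particular, $\dv f=0$ and
$\tr\big((\nabla f)^2\big)=\tr(T'^2)=6$. The general identity
\[\dv(\nabla_ff)=f(\dv f)+\Ric(f,f)+\tr\big((\nabla f)^2\big)\]
now reads $8=0-16+6$, which is false.
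\end{proof}

The second half of this proof can be replaced by Berndt's classification of
curvature-adapted hypersurfaces with constant principal curvatures \cite{Ber}.

\begin{proof}[\bf Proof of Theorem \ref{main} (iii)]
Suppose that the statement fails. By \eqref{EPS} and Corollary \ref{gap},
there are discrete groups $\Gamma_j$ of infinite covolume with
$\lambda_0(\Gamma_j\backslash\HH^2)\to16$. Choose ground states $u_j$. By
the gradient estimate and elliptic estimates on $\HH^2$, each covariant
derivative of $v_j=\log u_j$ of positive order is bounded uniformly in $j$.

Choose $\eta_j\in C_c^\infty(\Gamma_j\backslash\HH^2)$ with
$\int u_j^2\eta_j^2=1$ and $\int u_j^2|d\eta_j|^2\to0$. For a uniformly
bounded sequence of functions $F=(F_j)$, let $\E F$ be the limit of
$\int F_ju_j^2\eta_j^2$ along a non-principal ultrafilter. By \eqref{parts}, $\E(\D V)=0$
for sequences of locally Lipschitz fields with $V$ and $\D V$ uniformly bounded.
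So the proof of Proposition \ref{three} applies to this mean, with
$\lambda=\lambda_*=16$, $l=3$ and $L=24$.

By \eqref{R2}, $w$ and $x+3c+24$ have zero mean square. We may therefore
replace $x$ by $-24-3c$ in \eqref{R1} and \eqref{R3}. They become
\[\E a^2=\E(9c^2+48c-192),\qquad\E(c^2+6c-16)\leq0 .\]
Consequently,
\[\E a^2+\frac35\,\E(c+8)^2=\frac{48}{5}\,\E(c^2+6c-16)\leq0 .\]
Thus $a$, $c+8$ and $x$ have zero mean square. So do the smooth functions
\[F=t-16,\qquad F'=\widehat A(m,m)+384=3ct+384 .\]

Let $S$ be a sequence of tensor fields with uniformly bounded derivatives of
each order, and with $\E|S|^2=0$. The relation $\E\D(\nabla|S|^2)=0$ gives
$\E|\nabla S|^2\leq C\,\E|S|=0$. By induction, all covariant derivatives of $F$
and $F'$ have zero mean square. Hence there are indices $j_i\to\infty$ and
points $p_i\in\HH^2$ at which all derivatives of $F_{j_i}$ and $F'_{j_i}$ of
orders $0,\dots,i$ are smaller than $1/i$.

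Move $p_i$ to a fixed point $o$ by an isometry, normalize
$v_{j_i}(o)=0$, and pass to a subsequence converging smoothly on compact sets. The limit
$v$ satisfies $\Delta e^v=16e^v$, so it is real analytic. Its functions $F$
and $F'$ vanish to infinite order at $o$, hence identically. This means that
$t=16$, $c=-8$ and $\tr A=-32$ everywhere. Then $b=-v/4$ contradicts
Lemma \ref{nob}.
\end{proof}

\end{document}
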